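\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{thm1}{Theorem 1}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}

\newcommand{\WP}{Weil-Petersson}
\newcommand{\KE}{K\"ahler-Einstein}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}

\begin{document}

\title{Positive Curvature of the Weil-Petersson Metric on Moduli of
Canonically Polarized Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact complex manifold of dimension $n$ which is canonically
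polarized, that is, $K_X$ is ample. By the theorem of Aubin and Yau, $X$
carries a unique {\KE} metric of Ricci curvature $-1$. The $L^2$ norm of
harmonic Kodaira-Spencer forms defines a K\"ahler metric on the moduli space
of $X$, the {\WP} metric (\cite{Ko}). The basic example is the moduli space
$\mathcal{M}_{n,d}$ of smooth hypersurfaces of degree $d\ge n+3$ in
$\PP^{n+1}$, which is an orbifold.

For $n=1$ the sign of the curvature is classical. The holomorphic sectional,
Ricci and scalar curvatures are negative (\cite{Ah}), and so is the sectional
curvature (\cite{Tr}, \cite{Wo}). In 1986 Siu (\cite{Siu}) took up the problem
of extending this negativity to higher dimensions, and computed the curvature
tensor. In the form given by Schumacher (see \cite{Sch}), its value on a
harmonic Kodaira-Spencer form $A$ is
\begin{equation}\label{siu}
-2\int_X(\Box+1)^{-1}(|A|^2)\,|A|^2
-\int_X\big\langle(\Box-1)^{-1}(A\wedge A),\,A\wedge A\big\rangle .
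\end{equation}
The harmonic part of $A\wedge A$ contributes positively and everything else
negatively, so the formula leaves the sign of the holomorphic sectional
curvature undecided.

In this paper we show that negativity fails in every dimension $n\ge3$. We
use the strategy by which Huang (\cite{Hu}) found asymptotically flat planes
in Teichm\"uller space: pinch the manifold, compute in an explicit model of
the neck, and pass from the model to the true geometry by the maximum
principle, losing only bounded factors. Huang's neck is a cylinder, $xy=t$.
Ours is a family of cylinders $xy=t-g(z)$, with $z\in\C^{n-1}$. The new
difficulty is that the {\KE} metric on such a neck is not explicit. We avoid
it by showing that the {\WP} norm is a monotone function of the volume form
alone, so that a $C^0$ comparison with the model is enough. Our main theorem
is the following.

\begin{theorem}\label{main}
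For every $n\ge3$ and every $d\ge n+3$, the scalar curvature of the {\WP}
metric on $\mathcal{M}_{n,d}$ is not bounded from above. The same is true of
the Ricci curvature and of the holomorphic sectional curvature.
\end{theorem}

The positive curvature is created locally, at the neck, and is not special to
hypersurfaces. The same estimates give a quantitative statement for a single
degeneration.

\begin{theorem}\label{rate}
Let $n\ge3$, and let $\pi:\X\to\Delta$ be a proper holomorphic map from a
complex manifold onto a disc, with connected $n$-dimensional fibers and with
$K_\X$ relatively ample. Suppose that the critical points of $\pi$ form a
nonempty finite subset of $\pi^{-1}(0)$, and that near each of them
\[
\pi=xy+z_1^{n-1}+\dots+z_{n-1}^{n-1}
\]
in suitable coordinates. Then there are $c,C>0$ such that, for small $t\neq0$,
\[
c\log\frac1{|t|}\le\Big\|\frac{\partial}{\partial t}\Big\|^2_{WP}
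\le C\log\frac1{|t|},
\]
and there is a sequence $t_k\to0$ at which the curvature of the {\WP} metric
of the punctured disc is at least $c\,|t_k|^{-2}(\log\frac1{|t_k|})^{-3}$.
\end{theorem}

For $n=3$ the hypothesis says that the critical points are nondegenerate, so
Theorem \ref{rate} applies to every nodal degeneration of canonically
polarized threefolds with smooth total space. We also show that, for all
$n\ge 3$, every non-isotrivial Lefschetz pencil of canonically polarized
manifolds contains a point of positive curvature (Theorem \ref{pencil}). The
necks we use do not exist for $n=2$, and we make no claim about surfaces.

Because of the positive term in \eqref{siu}, hyperbolicity of these moduli
spaces has been proved by other means. Viehweg and Zuo (\cite{VZ}) used
auxiliary variations of Hodge structure. Schumacher (\cite{Sch}), To and Yeung
(\cite{TY}), and Berndtsson, P\u{a}un and Wang (\cite{BPW}) used Finsler
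metrics, in which higher Kodaira-Spencer maps offset that term. Schumacher
remarks that the {\WP} curvature ``seems not to satisfy any negativity
condition'' (\cite{Sch}), and Berndtsson speaks of an ``apparent positive
contribution'' (\cite{Be}). We know of no earlier example of canonically
polarized manifolds for which the positive term was shown to exceed the
others. Theorem \ref{main} shows that it can do so by an arbitrary amount.

The closest earlier results concern Calabi-Yau manifolds. There the {\WP}
metric is computed by periods (\cite{Ti}), and positive curvature has been
known since the work of Candelas, de la Ossa, Green and Parkes on the mirror
quintic (\cite{CDGP}). The rates in Theorem \ref{rate} are those of a conifold
point in that theory. For canonically polarized manifolds the period formula
is not available. The {\WP} metric has been estimated near normal crossing
degenerations (see \cite{Ru}), which are the direct analogue of pinching a
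geodesic on a Riemann surface.

The paper is organized as follows. Section 2 fixes notation and quotes two
known results. Section 3 contains the proofs of Theorems \ref{main} and
\ref{rate}. In \S3.1 we obtain the variational formulas and the monotonicity
in the volume form. In \S3.2 we describe the model necks and realize them on
hypersurfaces, and in \S3.3 we estimate the norm of a deformation in the model
case. In \S3.4 we construct potentials which compare the model with the {\KE}
volume form, and in \S3.5 we deduce the curvature estimates. Section 4 treats
Lefschetz pencils.

\section{Notations and Background}

In holomorphic coordinates we write $dV=\prod_j i\,dz^j\wedge d\bar z^j$ and
$\omega_E=\sum_j i\,dz^j\wedge d\bar z^j$. Repeated indices are summed. The
letters $c,C$ denote positive constants which may change from line to line,
and $a\sim b$ means $ca\le b\le Ca$.

We call a smooth volume form $\nu=e^\phi dV$ on a compact complex manifold $X$
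\emph{admissible} if the global form $\omega_\nu=\ddb\phi$ is positive. The
{\KE} volume form is the admissible volume form $\mu$ with
$\omega_\mu^n=n!\,\mu$.

For $T_X$-valued $(0,1)$-forms $A=A^j_{\bar k}\,d\bar z^k\otimes\partial_j$
and $A'$ we set
\[
q(A,A')=A^j_{\bar k}\,\overline{A'^{\,k}_{\bar j}},\qquad q(A)=q(A,A).
\]
This is the trace of $A\circ\overline{A'}$. It is a Hermitian form, indefinite
for $n>1$, and it involves no metric. For every Hermitian metric $h$ we have
$|q(A)|\le|A|_h^2$, and $q(A)=|A|_h^2$ if $h_{j\bar l}A^j_{\bar k}$ is
symmetric in $k$ and $l$.

Let $\pi:\X\to B\subset\C^m$ be a proper holomorphic submersion with
canonically polarized fibers $X_b$. A \emph{lift} of $v\in T_bB$ is a smooth
$(1,0)$ vector field $V$ along $X_b$ with $d\pi(V)=v$. We always write $\db V$
for the derivative along the fiber. It is a $T_{X_b}$-valued form which
represents the Kodaira-Spencer class of $v$, and every representative arises
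from a lift. The {\WP} norm is
\[
\|v\|_{WP}^2=G_{j\bar k}\,v^j\overline{v^k}=\int_{X_b}|A|^2\,\mu_b ,
\]
where $A$ is the representative which is harmonic for the {\KE} metric. Where
$G>0$, the Ricci form is $\Ric=-\ddb\log\det G$ and the scalar curvature
$\Scal$ is its trace. The curvature of a metric $\lambda|dt|^2$ on a curve is
$-\lambda^{-1}\partial_t\partial_{\bar t}\log\lambda$.

We will use two facts about holomorphic functions.
\begin{itemize}
\item[(F1)] Let $g_b(z)$ be holomorphic in $(z,b)$ near $(0,0)$, and suppose
that $|g_0|^{-2s}$ is integrable near $0$ for every $s\in(0,1)$. Then there is
$r>0$ such that, for every $s\in(0,1)$,
\[
\sup_{|b|\le r}\int_{|z|\le r}|g_b|^{-2s}\,dV<\infty .
\]
\item[(F2)] If $h$ is holomorphic near $0$ and $h(0)=0$, then
$|dh|\ge c|h|^{1-\theta}$ near $0$ for some $\theta\in(0,1)$.
\end{itemize}

The second is the gradient inequality of {\L}ojasiewicz (\cite{Lo}). The first
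follows from the semicontinuity theorems of Varchenko and of Demailly and
Koll\'ar. Let $c_z(g)$ be the supremum of the $s$ for which $|g|^{-2s}$ is
integrable near $z$. By \cite[Theorem 3.1]{DK}, a holomorphic family of
functions $h_p$ satisfies $c_0(h_p)\ge c_0(h_{p_0})$ for all $p$ near $p_0$.
Applied to the family $g_b(z+\cdot)$, this gives $c_z(g_b)\ge1$ for all
$(z,b)$ near $(0,0)$. By \cite[Theorem 0.2(3)]{DK}, if $K$ is compact,
$s<\inf_{z\in K}c_z(g)$, and $g'\to g$ uniformly near $K$, then
$|g'|^{-2s}\to|g|^{-2s}$ in $L^1(K)$. So the integral in (F1) is a finite
continuous function of $b$.

\section{{\WP} Curvature}

Our goal in this section is the main theorem, which we recall.

\begin{thm1}
For every $n\ge3$ and every $d\ge n+3$, the scalar curvature of the {\WP}
metric on $\mathcal{M}_{n,d}$ is not bounded from above. The same is true of
the Ricci curvature and of the holomorphic sectional curvature.
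\end{thm1}

A holomorphic sectional curvature is both a sectional and a bisectional
curvature, so we obtain:

\begin{cor}
For $n\ge3$ and $d\ge n+3$, neither the sectional nor the holomorphic
bisectional curvature of the {\WP} metric on $\mathcal{M}_{n,d}$ has an upper
bound.
\end{cor}

The proof does not use \eqref{siu}. We estimate the metric itself near a
singular fiber, and find that it blows up, but more slowly than any power. The
maximum principle then produces points of large positive curvature.

\subsection{Variational Formulas}

The first lemma is an identity of Bochner-Kodaira-H\"ormander type. For
Calabi-Yau fibers it contains the formula of \cite{Ti} for the {\WP} metric,
and computations of this kind underlie the curvature formulas of \cite{BPW}.

Let $\pi:\X\to\Delta$ be a proper holomorphic submersion onto a disc. We use
local coordinates $(z^0,z^1,\dots,z^n)$ with $z^0=t=\pi$, and let capital
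indices run from $0$ to $n$. Let $\nu_t=e^\Phi dV$ be a smooth family of volume
forms on the fibers. The divergence of a $(1,0)$ vector field with respect to
$\nu_t\wedge i\,dt\wedge d\bar t$ is $\dv V=\partial_JV^J+\Phi_JV^J$.

\begin{lem}\label{second}
Let $V$ be a lift of $a\,\partial/\partial t$, where $a=0$ or $1$. Then
\[
\int_{X_t}q(\db V)\,\nu_t=
\int_{X_t}\Big(|\dv V|^2+\Phi_{J\bar K}V^J\overline{V^K}\Big)\nu_t
-a\,\partial_t\partial_{\bar t}\int_{X_t}\nu_t .
\]
\end{lem}

\begin{proof}
Extend $V$ to a smooth lift along the nearby fibers. For a smooth function $h$
on $\X$ we have
\begin{equation}\label{first}
a\,\partial_t\int_{X_t}h\,\nu_t=\int_{X_t}(Vh+h\dv V)\,\nu_t ,
\end{equation}
by the divergence theorem for $hV$ multiplied by a test function of $t$. We
use \eqref{first} with $h=1$, and then its complex conjugate, to find
\[
a\,\partial_t\partial_{\bar t}\int_{X_t}\nu_t
=\int_{X_t}\big(\overline V(\dv V)+|\dv V|^2\big)\nu_t .
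\]
The formula $\Xi^J=\overline{V^K}\,\partial_{\bar K}V^J$ defines a global
vector field. It is tangent to the fibers because $V^0$ is constant. For the
same reason $\partial_J\overline{V^K}\,\partial_{\bar K}V^J=q(\db V)$. Hence
\begin{align*}
\dv\Xi&=q(\db V)+\overline{V^K}\,\partial_{\bar K}\partial_JV^J+\Phi_J\Xi^J\\
&=q(\db V)+\overline V(\dv V)-\Phi_{J\bar K}V^J\overline{V^K}.
\end{align*}
The integral of $\dv\Xi$ over $X_t$ vanishes, and the lemma follows.
\end{proof}

For an admissible volume form $\nu$ on $X$ and a class $\kappa\in H^1(X,T_X)$
we define
\[
N_\nu(\kappa)=\inf\Big\{\int_Xq(A)\,\nu\ :\ A\text{ represents }\kappa\Big\}.
\]
The expression of the {\WP} norm as $\int q(A)\mu$ for harmonic $A$ is
standard (\cite{Sch}). The pairing $\int q(A,A')\nu$ for a general volume form
appears, as a symplectic form, in the moment map picture of Donaldson and of
Garc\'{\i}a-Prada, Salamon and Trautwein (\cite{GST}). What we need is part
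(iii) of the next lemma.

\begin{lem}\label{mono}
Let $\nu$ and $\nu'$ be admissible.
\begin{itemize}
\item[(i)] The infimum $N_\nu(\kappa)$ is attained at a representative
$A_\nu$ which depends linearly on $\kappa$ and satisfies
$q(A_\nu)=|A_\nu|^2_{\omega_\nu}$ at every point.
\item[(ii)] For the {\KE} volume form, $N_\mu(\kappa)=\|\kappa\|^2_{WP}$.
\item[(iii)] If $\nu\le M\nu'$ for a constant $M$, then $N_\nu\le MN_{\nu'}$.
\end{itemize}
\end{lem}

\begin{proof}
Identify $T_X$ with $\Omega_X^{n-1}\otimes K_X^{-1}$, so that a representative
$A$ becomes a $K_X^{-1}$-valued $(n-1,1)$-form $u$. The volume form
$\nu=e^\phi dV$ is a Hermitian metric on $K_X^{-1}$ with curvature
$-\omega_\nu$. Let $A=A_\nu$ be the representative for which $u$ is harmonic
with respect to this metric and the K\"ahler form $\omega_\nu$.

We argue as in \cite[Lemma 2.3]{BPW}. Let $D'=e^{-\phi}\partial e^\phi$ be the
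$(1,0)$ part of the Chern connection. The curvature term in the
Bochner-Kodaira-Nakano identity vanishes in total degree $n$, so $D'u=0$. Then
$(D'\db+\db D')u=0$, which says that $\omega_\nu\wedge u=0$. In coordinates
these two equations read
\[
\partial_j(e^\phi A^j_{\bar k})=0,\qquad
\phi_{j\bar l}A^j_{\bar k}=\phi_{j\bar k}A^j_{\bar l}.
\]
The second gives $q(A)=|A|^2_{\omega_\nu}$. The first shows that, for any
smooth $(1,0)$ field $\zeta$, the function $q(A,\db\zeta)$ is the divergence
of $A^j_{\bar k}\overline{\zeta^k}\partial_j$ with respect to $\nu$. Therefore
\[
\int_Xq(A+\db\zeta)\,\nu=\int_Xq(A)\,\nu+\int_Xq(\db\zeta)\,\nu .
\]
The last integral is nonnegative, by Lemma \ref{second} for the constant
family with $a=0$. This proves (i).

When $\nu=\mu$, the identification of $T_X$ with
$\Omega_X^{n-1}\otimes K_X^{-1}$ is an isometry. So $A_\mu$ is the usual
harmonic representative, which gives (ii). Finally, since $q(A_{\nu'})\ge0$
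pointwise,
\[
N_\nu(\kappa)\le\int_Xq(A_{\nu'})\,\nu\le M\int_Xq(A_{\nu'})\,\nu'
=MN_{\nu'}(\kappa).\qedhere
\]
\end{proof}

\subsection{Necks Fibered by Cylinders}

From now on $n\ge3$. We write $Z=(Z_0,\dots,Z_n)=(x,y,z)$, with
$z\in\C^{n-1}$. A \emph{pinching family} is a proper holomorphic map
$\pi:\X\to B$ from a complex manifold onto a neighborhood of $0\in\C^m$, with
connected $n$-dimensional fibers, such that:
\begin{itemize}
\item $K_\X$ carries a smooth Hermitian metric with positive curvature form
$\Theta$;
\item $X_0$ contains finitely many critical points of $\pi$. Near each of them
$\pi$ is isomorphic to the projection of $\{(Z,b):f_b(Z)=0\}$ to $B$, where
\[
f_b(Z)=xy+g_b(z),\qquad g_0(z)=z_1^{a_1}+\dots+z_{n-1}^{a_{n-1}},
\]
$g_b(z)$ is holomorphic in $(z,b)$, all $a_j\ge2$, and
$\beta=\sum_j1/a_j\ge1$.
\end{itemize}
We call such a chart a \emph{neck} of exponent $\beta$. The family is
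\emph{simple} if $m=1$ and $g_t=g_0-t$ in each neck. In that case $Z$ is a
coordinate on $\X$ and $\pi=f_0$. Over a small disc, the family in Theorem
\ref{rate} is a simple pinching family with $\beta=1$. Indeed a power of
$K_\X$ embeds it in the product of a projective space and the disc, and this
provides $\Theta$.

The function $f_0$ is homogeneous under the dilations
\[
T_r(x,y,z)=(r^{1/2}x,\,r^{1/2}y,\,r^{1/a_1}z_1,\dots,r^{1/a_{n-1}}z_{n-1}),
\qquad r>0 .
\]
We have $f_0\circ T_r=rf_0$ and $T_r^*dV=r^{2+2\beta}dV$. Let $\varrho$ be the
smooth function on $\C^{n+1}\setminus\{0\}$ which equals $1$ on the unit
sphere and satisfies $\varrho\circ T_r=r\varrho$.

Since $g_0$ has no critical point except $0$, the function $|g_0|^{-2s}$ is
locally integrable away from $0$ for $s<1$. Dilating a shell in $\C^{n-1}$ by
$T_r$ multiplies its integral by $r^{2\beta-2s}$. As $\beta\ge1$, it is
integrable near $0$ too, and (F1) applies.

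In each neck put $U_k=\{|Z|<kr_0\}$. We fix $r_0$ so small that the charts are
defined and disjoint over $\overline{U_3}$, and that (F1) holds on
$|z|\le r_0$. We fix a cutoff function $\chi$, equal to $1$ on $U_1$ and
supported in $U_2$. We shrink $B$ finitely many times without comment, and all
constants are independent of $b$. In particular, we may assume that
$|df_b|\ge c$ on $U_3\setminus U_1$, and that all critical points of $\pi$ lie
in the sets $U_1$. Let $B^\circ$ be the set of regular values. For
$b\in B^\circ$ we measure the width of the necks by
\[
\ell(b)=\min\Big\{1,\ \inf_{X_b\cap U_1}|df_b|\Big\}>0,
\]
where the infimum is taken over all necks.

The coordinates on $B$ identify $K_\X|_{X_b}$ with $K_{X_b}$. So the metric on
$K_\X$ gives volume forms $\nu_b=e^\Phi dV$ on the smooth fibers, with
$\ddb\Phi=\Theta$. They are admissible, with $\omega_b=\Theta|_{X_b}$. We call
them the \emph{model volume forms}. In a neck $K_\X$ is generated by the
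residue form $dZ/df_b$. Hence on $X_b\cap U_3$
\begin{equation}\label{model}
\omega_b\sim\omega_E,\qquad
\nu_b\sim\sigma_b:=\frac{\omega_E^n}{n!\,|df_b|^2}
=\frac{dV_x\,dV_z}{|x|^2},
\end{equation}
where the last expression holds for $x\ne0$. Outside the sets $U_1$ we have
$\nu_b\sim\omega_b^n$. In particular
\begin{equation}\label{big}
\nu_b\ge c\,\omega_b^n\quad\text{on all of }X_b .
\end{equation}

We now produce a neck of exponent $1$ on a hypersurface of any degree
$d\ge n+3$. Let $[W:Z]$ be homogeneous coordinates on $\PP=\PP^{n+1}$, and let
$S_d$ be the space of forms of degree $d$. For $F\in S_d$, let
$J(F)\subset S_d$ be the span of the products of a linear form and a partial
derivative of $F$. It contains $F$. If $X=\{F=0\}$ is smooth, the
Kodaira-Spencer map identifies $S_d/J(F)$ with $H^1(X,T_X)$. This follows from
the normal bundle and Euler sequences, since $n\ge3$.

\begin{lem}\label{hyp}
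There are $F_0,P_1,\dots,P_m\in S_d$ such that the hypersurfaces defined by
$F_b=F_0+\sum_kb_kP_k$, for small $b=(t,w)\in\C\times\C^{m-1}$, form a pinching
family with the following properties.
\begin{itemize}
\item[(i)] There is one neck. It has $\beta=1$, and the restriction of the
family to $\{w=0\}$ is simple.
\item[(ii)] $\dim J(F_b)=(n+2)^2$, and $P_1,\dots,P_m$ is a basis of a
complement of $J(F_b)$, for all small $b$, including $b=0$.
\end{itemize}
In particular, $B^\circ$ is locally an orbifold chart of $\mathcal{M}_{n,d}$.
\end{lem}

\begin{proof}
Put
\[
F_0=W^{d-2}xy+W^{d-n+1}\sum_{j=1}^{n-1}z_j^{n-1}+\sum_{j=0}^n\alpha_jZ_j^d .
\]
The linear system spanned by the $Z_j^d$ and by the sum of the first two terms
has the single base point $p=[1:0]$. By Bertini's theorem, for general nonzero
$\alpha_j$ the hypersurface $X_0$ is smooth away from $p$. In the chart $W=1$,
the function $F_0$ is the sum of a function of $(x,y)$ with a nondegenerate
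critical point and of functions of the single variables $z_j$ which vanish to
order $n-1$. So a local change of coordinates brings it to the form
$xy+\sum z_j^{n-1}$.

Suppose that $l\,\partial_WF_0+\sum l_j\,\partial_{Z_j}F_0=0$ with linear
forms $l,l_j$. Reducing modulo $W^2$ gives $\sum\alpha_jl_jZ_j^{d-1}=0$. The
terms of this sum have no monomial in common, so all $l_j=0$, and then $l=0$.
Thus $J(F_0)$ has the maximal dimension $(n+2)^2$. All its elements vanish at
$p$, so we can extend $P_1=-W^d$ to a basis $P_1,\dots,P_m$ of a complement.
Then (ii) holds by continuity.

The total space $\X\subset\PP\times B$ is smooth because $P_1(p)\ne0$. Its
canonical bundle is $\OO(d-n-2)$, and we take
$\Theta=(d-n-2)\,\omega_{FS}+\ddb|b|^2$. In the local coordinates found above,
we apply the holomorphic Morse lemma in $(x,y)$, with $(z,b)$ as parameters.
It brings $F_b(1,\cdot)$ to the form $xy+g_b(z)$, where $g_b(z)$ is the
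critical value in $(x,y)$. For $w=0$ this value is $\sum z_j^{n-1}-t$, which
proves (i).
\end{proof}

\subsection{Estimates in the Model Case}

For $b\in B^\circ$ and $v\in\C^m$, let $N_b(v)$ be the value of $N_{\nu_b}$ on
the Kodaira-Spencer class of $v$. By Lemma \ref{mono} it is a nonnegative
Hermitian form in $v$. We write $L=\log(1/|t|^2)$.

\begin{pro}\label{est}
The following estimates hold for small $b\in B^\circ$.
\begin{itemize}
\item[(a)] In any pinching family,
$N_b(v)\le C_\ep\,\ell(b)^{-\ep}|v|^2$ for every $\ep>0$.
\item[(b)] In a simple pinching family, $N_t(\partial/\partial t)\le CL$.
\item[(c)] In a simple pinching family with a neck of exponent $1$,
$N_t(\partial/\partial t)\ge cL$.
\item[(d)] In the family of Lemma \ref{hyp}, $N_b(v)\ge c|v|^2$.
\end{itemize}
The neighborhood of $0$ in (a) does not depend on $\ep$.
\end{pro}

For the upper bounds we may test $N_b$ with any lift. Fix a smooth lift $V^0$
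of a coordinate vector field, defined away from the critical set. We use
$V=\chi V^1+(1-\chi)V^0$, with an explicit lift $V^1$ in each neck. The part of
$X_b$ outside the sets $U_1$ contributes $O(1)$ to $\int q(\db V)\nu_b$. By
\eqref{model}, it remains to bound the integral of $|q(\db V^1)|\,\sigma_b$
over $X_b\cap U_1$.

\begin{proof}[Proof of (a)]
It suffices to treat $v=\partial/\partial b_k$. Take
\[
V^1=\frac{\partial}{\partial b_k}-\frac{\partial f_b}{\partial b_k}\,
\frac{1}{|df_b|^2}\sum_j\overline{\frac{\partial f_b}{\partial Z_j}}\,
\frac{\partial}{\partial Z_j}.
\]
The Euclidean norm of $\db V^1$ is at most $C|df_b|^{-2}$. We have
$|df_b|^2\ge|x|^2+|y|^2$ and $|df_b|\ge\ell(b)$. So for $0<\ep<1$
\[
|q(\db V^1)|\le C|df_b|^{-4}\le C\,\ell(b)^{-2\ep}(|x|^2+|y|^2)^{\ep-2}.
\]
We integrate first over a cylinder $xy=s$, with $s\ne0$. The substitution
$x\mapsto|s|^{1/2}x$ gives
\[
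\int_{\C^*}\Big(|x|^2+\frac{|s|^2}{|x|^2}\Big)^{\ep-2}\frac{dV_x}{|x|^2}
=C_\ep|s|^{\ep-2}.
\]
Taking $s=-g_b(z)$ and integrating in $z$, we obtain
\[
\int_{X_b\cap U_1}|q(\db V^1)|\,\sigma_b\le
C_\ep\,\ell(b)^{-2\ep}\int_{|z|\le r_0}|g_b|^{\ep-2}\,dV_z .
\]
The last integral is bounded by (F1). Since $\ep$ is arbitrary, (a) follows.
\end{proof}

\begin{proof}[Proof of (b)]
Choose a smooth $(1,0)$ field $V^1$ along the unit sphere with
$df_0(V^1)=1$, and extend it by $V^1(T_rZ)=r^{-1}T_rV^1(Z)$. Then
$df_0(V^1)=1$ on $\C^{n+1}\setminus\{0\}$, so $V^1$ lifts
$\partial/\partial t$. The function $q(\db V^1)$, computed along the level
sets of $f_0$, is smooth on $\C^{n+1}\setminus\{0\}$. The map $T_r$ sends level
sets biholomorphically to level sets and carries $V^1$ to $rV^1$. Since $q$
involves no metric, $q(\db V^1)\circ T_r=r^{-2}q(\db V^1)$. Therefore
\[
|q(\db V^1)|\le C\varrho^{-2}.
\]
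On the shell $1\le\varrho\le2$ we have $df_0\ne0$, so its intersections with
the level sets have bounded $\sigma$-volume. By scaling,
$X_t\cap\{r\le\varrho\le2r\}$ has $\sigma_t$-volume at most $Cr^{2\beta}$. This
set is empty unless $r\ge c|t|$, because $|f_0|\le C\varrho$. Summing over
$r\in2^{\mathbb Z}$,
\[
\int_{X_t\cap U_1}|q(\db V^1)|\,\sigma_t\le C\sum_{c|t|\le r\le C}r^{2\beta-2}
\le CL.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (c)]
Let $I(t)=\int_{X_t}\nu_t$. Since $\Theta>0$, Lemma \ref{second} gives
\begin{equation}\label{low}
N_t(\partial/\partial t)\ge-\partial_t\partial_{\bar t}I(t).
\end{equation}
Fiber integrals such as $I$ have full asymptotic expansions (\cite{Ba}). We
need the sign of one coefficient, and compute it directly.

The measure $I\,dV_t$ is the push-forward by $\pi$ of a smooth positive volume
form on $\X$. By a partition of unity, $I$ is a smooth function plus one term
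$I_\rho$ for each neck. Here $I_\rho\,dV_t=(f_0)_*(\rho\,dV)$, with
$\rho\in C_c^\infty(\C^{n+1})$ and $\rho(0)>0$. We claim that the Fourier
transform satisfies
\begin{equation}\label{four}
\widehat{I_\rho}(\xi)=\int e^{i\,\mathrm{Re}(\xi f_0)}\rho\,dV
=c_1|\xi|^{-2-2\beta}+O(|\xi|^{-2-2\beta-\delta})
\end{equation}
as $\xi\to\infty$ in $\C$, with $c_1>0$ and $\delta>0$.

After a linear change in $(x,y)$ we have $f_0=\sum_{j=0}^nZ_j^{k_j}$, with
$k_j\ge2$ and $\sum1/k_j=1+\beta$. Put $\delta=\min1/k_j$. Let $\eta$ be a
compactly supported cutoff equal to $1$ near $0$, and write
\[
\rho=\rho(0)\prod_j\eta(|Z_j|)+\rho_1,\qquad\rho_1(0)=0 .
\]
For the first term, the integral in \eqref{four} is a product of integrals
over $\C$. The push-forward of $\eta(|Z_j|)\,dV$ by $s=Z_j^k$ has density
$k^{-1}|s|^{2/k-2}\eta(|s|^{1/k})$. The Fourier transform of the Riesz kernel
$|s|^{2/k-2}$ on $\C$ is a positive multiple of $|\xi|^{-2/k}$. The cutoff
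changes the kernel by a smooth function whose derivatives of high order are
integrable, so it changes the transform by a term which decreases rapidly at
infinity. The product gives the main term of \eqref{four}.

For $\rho_1$ we use a partition of unity
$1=\sum_{r\in2^{\mathbb Z}}\vartheta(\varrho/r)$, with
$\vartheta\in C_c^\infty(0,\infty)$. Only $r\le C$ contribute. After the
substitution $T_r$, the piece of index $r$ is
\[
r^{2+2\beta}\int e^{i\,\mathrm{Re}(r\xi f_0)}\,\vartheta(\varrho)\,
(\rho_1\circ T_r)\,dV .
\]
On the support of $\vartheta(\varrho)$, the function $\rho_1\circ T_r$ and each
of its derivatives are $O(r^\delta)$, and $df_0\neq0$. Integration by parts
bounds this piece by $C_Mr^{2+2\beta+\delta}(1+r|\xi|)^{-M}$ for every $M$. The
sum over $r$ is $O(|\xi|^{-2-2\beta-\delta})$, which proves \eqref{four}.

The Fourier transform of $-\partial_t\partial_{\bar t}I_\rho$ is
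$\frac14|\xi|^2\widehat{I_\rho}$. If $\beta>1$ it is integrable, and
$\partial_t\partial_{\bar t}I_\rho$ is bounded. If $\beta=1$ it equals
$\frac14c_1(1+|\xi|^2)^{-1}$ plus an integrable function. The inverse transform
of $(1+|\xi|^2)^{-1}$ is the Bessel kernel of the plane, which near $0$ is a
positive multiple of $L$ plus a bounded function. Adding the contributions of
all necks gives $-\partial_t\partial_{\bar t}I=c_2L+O(1)$ with $c_2>0$. Now (c)
follows from \eqref{low}.
\end{proof}

\begin{proof}[Proof of (d)]
Let $P=\sum v_kP_k$. A lift of $v$ is a pair $(V,v)$, where $V$ is a smooth
section of $T_\PP|_{X_b}$ with $dF_b(V)=-P$. Here we regard $dF_b$ as a bundle
map $T_\PP|_{X_b}\to\OO(d)|_{X_b}$. We choose the lift with
$\db V=A_{\nu_b}$, and use Fubini-Study norms. By Lemma \ref{mono}(i) and
\eqref{big},
\begin{equation}\label{d1}
N_b(v)\ge c\int_{X_b}|\db V|^2\,\omega_{FS}^n .
\end{equation}

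Fix a smooth hypersurface $Q\subset\PP$ of degree $d+1$ which misses $p$ and
is transverse to $X_0$. For small $b$, and for $\tau$ in a small compact
neighborhood $\mathcal N$ of the identity in $U(n+2)$, the varieties
$Y=X_b\cap\tau Q$ form a smooth family of complete intersections. They have
dimension $n-1\ge2$, so $H^1(Y,\OO)=0$, and every section of $\OO_Y(1)$ is a
linear form. By the Euler sequence, $H^0(Y,T_\PP|_Y)$ consists of the linear
vector fields, and has constant dimension $(n+2)^2-1$.

The eigenvalues of $\db^*\db$ on sections of $T_\PP|_Y$ are continuous in
$(b,\tau)$. Since the kernel has constant dimension, the first positive
eigenvalue is bounded below. So there is a linear vector field $\zeta$ with
\[
\|V-\zeta\|_{L^2(Y)}\le C\|\db V\|_{L^2(Y)} .
\]
Applying $dF_b$, we get $\|P+P'\|_{L^2(Y)}\le C\|\db V\|_{L^2(Y)}$ for some
$P'\in J(F_b)$. The forms of degree $d$ which vanish on $Y$ are the multiples
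of $F_b$. Thus the $L^2(Y)$ norm is a norm on $S_d/\C F_b$, and it is
continuous in $(b,\tau)$. Since $F_b\in J(F_b)$, Lemma \ref{hyp}(ii) gives
\[
\|P+P'\|_{L^2(Y)}\ge c\,\mathrm{dist}(P,J(F_b))\ge c|v| .
\]
We conclude that
\begin{equation}\label{d2}
|v|^2\le C\int_{X_b\cap\tau Q}|\db V|^2\,\omega_{FS}^{n-1}
\qquad\text{for all }\tau\in\mathcal N .
\end{equation}

The average over $\tau\in U(n+2)$ of the logarithm of the norm of the equation
of $\tau Q$ is a constant function on $\PP$. By the Poincar\'e-Lelong formula
on $X_b$, the average of the currents $[X_b\cap\tau Q]$ is therefore a fixed
multiple of $\omega_{FS}$. Integrating \eqref{d2} over $\mathcal N$, and then
enlarging $\mathcal N$ to the whole group, we obtain
$|v|^2\le C\int_{X_b}|\db V|^2\omega_{FS}^n$. With \eqref{d1} this proves (d).
\end{proof}

\subsection{Constructed Potentials}

We now compare the model volume forms $\nu_b$ with the {\KE} volume forms
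$\mu_b$. Uniform estimates of this type are known in great generality from
pluripotential theory (see \cite{DGG}). For our necks an explicit potential
and the maximum principle suffice.

\begin{lem}\label{bar}
In any pinching family we have, for every $\ep>0$,
\[
c_\ep\,\ell(b)^\ep\,\nu_b\le\mu_b\le C\nu_b .
\]
In a simple pinching family, $\mu_t\sim\nu_t$.
\end{lem}

\begin{proof}
Write $\mu_b=e^\varphi\nu_b$. The {\KE} equation is
\begin{equation}\label{ma}
(\omega_b+\ddb\varphi)^n=n!\,e^\varphi\nu_b .
\end{equation}
At a maximum of $\varphi$ the left side is at most $\omega_b^n$. By
\eqref{big}, $e^\varphi\le C$.

For the lower bound, let $0<\gamma\le1$. Let $R=(|Z|^2+1)^{1/2}$, or, if the
family is simple, allow also $R=|Z|$. The latter is smooth on $X_t$, since
$X_t$ does not contain $Z=0$. We define
\[
\psi=c_\gamma\,\chi\cdot\big(|df_b|^{2\gamma}+R\big)
\]
in each neck, and $\psi=0$ elsewhere. This function is smooth on $X_b$ and
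bounded independently of $b$. Outside the sets $U_1$ its derivatives are also
uniformly bounded. We choose $c_\gamma>0$ so small that there
$\omega_b+\ddb\psi\ge\frac12\omega_b$, and hence
$(\omega_b+\ddb\psi)^n\ge c\,\nu_b$.

For a nowhere vanishing holomorphic map $h=(h_j)$ to a Hermitian vector space,
the Cauchy-Schwarz inequality gives
\[
\ddb|h|^{2\gamma}\ge\gamma^2|h|^{2\gamma-2}\sum_j i\,dh_j\wedge d\bar h_j .
\]
We apply this to both terms of $\psi$, with exponent $\frac12$ for $R$. Since
$x$ and $y$ are among the partial derivatives of $f_b$, we find on
$X_b\cap U_1$
\[
\ddb\psi\ge c\Big(R^{-1}\omega_E+|df_b|^{2\gamma-2}
(i\,dx\wedge d\bar x+i\,dy\wedge d\bar y)\Big),
\]
where $c$ depends on $\gamma$. Each tangent space of $X_b$ is a hyperplane, so
it meets the $(x,y)$-plane in at least a line. Thus the restriction of
$i\,dx\wedge d\bar x+i\,dy\wedge d\bar y$ has trace at least $1$. Using
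\eqref{model},
\[
(\omega_b+\ddb\psi)^n\ge cR^{1-n}|df_b|^{2\gamma-2}\omega_E^n
\ge cR^{1-n}|df_b|^{2\gamma}\,\nu_b .
\]

At a minimum of $\varphi-\psi$ we have
$\omega_b+\ddb\varphi\ge\omega_b+\ddb\psi>0$. Since $\psi$ is bounded,
\eqref{ma} yields
\[
\min_{X_b}e^\varphi\ge c\,\min\Big\{1,\ \inf_{X_b\cap U_1}
R^{1-n}|df_b|^{2\gamma}\Big\}.
\]
With $R=(|Z|^2+1)^{1/2}$ the right side is at least $c\,\ell(b)^{2\gamma}$, and
$\gamma$ is arbitrary. In a simple family we take $R=|Z|$ and $\gamma=1/a$,
where $a$ is the largest of the $a_j$ over all necks. Then
$|df_t|=|df_0|\ge c|Z|^{a-1}$ and $2\gamma(a-1)<2\le n-1$. So the right side is
bounded below by a positive constant.
\end{proof}

By Lemma \ref{mono}(ii) and (iii), the comparison passes to the norms:
\begin{equation}\label{transfer}
c_\ep\,\ell(b)^\ep N_b(v)\le\|v\|^2_{WP}\le CN_b(v).
\end{equation}
On fibers which belong to a simple pinching subfamily, the factor
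$c_\ep\ell(b)^\ep$ can be replaced by a constant, for all $v$.

\subsection{Proof of the Main Theorem}

We begin with Theorem \ref{rate}, where the argument is one-dimensional.

\begin{proof}[Proof of Theorem \ref{rate}]
Let $\lambda=\|\partial/\partial t\|^2_{WP}$. Proposition \ref{est}(b), (c) and
\eqref{transfer} give $\lambda\sim L$ on a punctured disc $0<|t|\le r$. For
$\eta\ge0$ put
\[
\Psi_\eta=\log\lambda-\tfrac12\log L-\eta L .
\]
If $\eta>0$, then $\Psi_\eta\to-\infty$ as $t\to0$, so $\Psi_\eta$ has a
maximum at some point $t_\eta$. On the other hand $\Psi_0$ is not bounded above.
Therefore $\Psi_0(t_\eta)\ge\max\Psi_\eta\to\infty$ as $\eta\to0$, and so
$t_\eta\to0$. For small $\eta$ the maximum is interior. Since $L$ is harmonic,
at $t_\eta$ we have
\[
0\ge\partial_t\partial_{\bar t}\Psi_\eta
=\partial_t\partial_{\bar t}\log\lambda+\frac1{2|t|^2L^2}.
\]
The curvature at $t_\eta$ is thus at least
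$1/(2\lambda|t|^2L^2)\ge c/(|t|^2L^3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the family of Lemma \ref{hyp}, with $b=(t,w)$. Let $G(b)$ be the matrix
of the {\WP} metric on $B^\circ$. Let $\D(b)$ be the discriminant of $F_b$. It
is a polynomial whose zero set in $B$ is $B\setminus B^\circ$. Put
$\Lambda=\log(1/|\D|^2)$, a pluriharmonic function on $B^\circ$. Fix a closed
ball $B'\subset B$ about $0$, so small that $\Lambda\ge2$ on it and that $0$ is
the only zero of $\D$ in $B'\cap\{w=0\}$.

We first note that $|\D(b)|\le C\ell(b)$. Indeed, take a point of
$X_b\cap U_1$. In the chart $W=1$, subtract from $F_b$ the affine function
which vanishes at this point and has the same differential there. The result
defines a singular hypersurface, and it differs from $F_b$ by at most
$C|df_b|$ in $S_d$. The claim follows because the discriminant is locally
Lipschitz.

By Proposition \ref{est}(a), (d) and \eqref{transfer}, we now have on
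$B'\cap B^\circ$, for every $\ep>0$,
\begin{equation}\label{sub}
C_\ep^{-1}e^{-\ep\Lambda}\,\mathrm{Id}\le G\le C_\ep e^{\ep\Lambda}\,\mathrm{Id}.
\end{equation}
Along $\{w=0\}$ the family is simple. There Proposition \ref{est}(c), (d) show
that all eigenvalues of $G$ are at least $c$, and that the largest is at least
$cL$. Also $\Lambda(t,0)\sim L$. Hence, for small $t$,
\begin{equation}\label{grow}
\det G(t,0)\ge c\,\Lambda(t,0).
\end{equation}

For $\eta\ge0$ define on $B'\cap B^\circ$
\[
\Psi_\eta=\log\det G-\tfrac12\log\Lambda-(\eta+|w|^2)\Lambda .
\]
If $\eta>0$, then \eqref{sub} shows that $\Psi_\eta\to-\infty$ as $\D\to0$. So
$\Psi_\eta$ has a maximum at some point $b_\eta$. By \eqref{grow}, $\Psi_0$ is
not bounded above, and therefore
\[
\Psi_0(b_\eta)\ge\max\Psi_\eta\longrightarrow\infty\qquad(\eta\to0).
\]
For each $s>0$, the function $\Psi_0$ is bounded above on $\{|\D|\ge s\}$ by
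compactness, and on $\{|w|\ge s\}$ by \eqref{sub}. So every limit point of
$b_\eta$ satisfies $\D=0$ and $w=0$. It follows that $b_\eta\to0$. In
particular the maximum is interior for small $\eta$, and
$\Lambda(b_\eta)\to\infty$.

At $b_\eta$ we have $\ddb\Psi_\eta\le0$, that is,
\[
\Ric\ge\frac{i\,\partial\Lambda\wedge\db\Lambda}{2\Lambda^2}
-i\,\partial\Lambda\wedge\db|w|^2-i\,\partial|w|^2\wedge\db\Lambda
-\Lambda\,\ddb|w|^2 .
\]
We take the trace with respect to $G$, and estimate the two mixed terms by
\[
2\,|\partial\Lambda|_G\,\big|\partial|w|^2\big|_G\le
\frac{|\partial\Lambda|^2_G}{4\Lambda^2}
+4\Lambda^2\big|\partial|w|^2\big|_G^2 .
\]
This gives
\[
\Scal(b_\eta)\ge\frac{|\partial\Lambda|^2_G}{4\Lambda^2}-C\Lambda^2\|G^{-1}\| .
\]
By (F2), the Euclidean norm of $\partial\Lambda$ satisfies
$|\partial\Lambda|^2=|d\D|^2/|\D|^2\ge c\,e^{\theta\Lambda}$ near $0$. We apply
\eqref{sub} with $\ep=\theta/3$ and obtain
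\[
\Scal(b_\eta)\ge c\,\Lambda^{-2}e^{2\theta\Lambda/3}
-C\Lambda^2e^{\theta\Lambda/3},\qquad\Lambda=\Lambda(b_\eta).
\]
The right side tends to $+\infty$ as $\eta\to0$.

At each point of a K\"ahler manifold, the scalar curvature is a positive
dimensional constant times the average of the Ricci curvature over unit
vectors. The same holds for the average of the holomorphic sectional
curvature. So these two curvatures are not bounded above either.
\end{proof}

\section{The Case of Lefschetz Pencils}

An ordinary double point is a neck of exponent $(n-1)/2$. For $n\ge4$ the lower
bound in Proposition \ref{est}(c) does not apply to it. Over $\PP^1$, however,
the upper bound alone forces positive curvature.

\begin{theorem}\label{pencil}
Let $\X$ be a projective manifold of dimension $n+1\ge4$. Let
$\pi:\X\to\PP^1$ be a morphism with connected fibers and only nondegenerate
critical points, with $K_\X$ relatively ample. If the Kodaira-Spencer map is
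not identically zero, then at some regular value the {\WP} metric is
nondegenerate and has positive curvature.
\end{theorem}

\begin{proof}
Choose a coordinate $t$ for which $\infty$ is a regular value, and let
$t_1,\dots,t_k$ be the critical values. Put
$\lambda=\|\partial/\partial t\|^2_{WP}$. This function is continuous at
regular values, and smooth on a dense open set of them whose complement is
finite. We have $\lambda=O(|t|^{-4})$ at infinity. Near $t_j$ the family is a
simple pinching family, so Proposition \ref{est}(b) and \eqref{transfer} give
$\lambda\le C\log(1/|t-t_j|)$.

In fact $\lambda$ is smooth at every regular value, since the {\WP} form is
the fiber integral of a smooth form (\cite{Sch}). Suppose that the curvature is
nonpositive wherever $\lambda>0$. Then
\[
\log\lambda+\frac1{k+1}\sum_{j=1}^k\log|t-t_j|
\]
is subharmonic on $\C\setminus\{t_1,\dots,t_k\}$. It tends to $-\infty$ at each
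$t_j$ and at infinity. By the maximum principle it is identically $-\infty$.
Thus $\lambda\equiv0$, contrary to the hypothesis.
\end{proof}

The theorem applies to every non-isotrivial Lefschetz pencil in a very ample
linear system $|H|$ on a projective manifold $M$ of dimension at least $4$,
provided that $K_M+H$ is ample. By the Gauss equation, the curvature of a
holomorphic curve is at most the ambient holomorphic sectional curvature. So
every such pencil of hypersurfaces of degree $d\ge n+3$ is somewhere tangent to
a direction of positive holomorphic sectional curvature in $\mathcal{M}_{n,d}$.

\begin{thebibliography}{CDGP}

\bibitem[Ah]{Ah} L. Ahlfors, Curvature properties of Teichm\"uller's space,
\emph{J. Analyse Math.} 9 (1961), 161--176.

\bibitem[Ba]{Ba} D. Barlet, D\'eveloppement asymptotique des fonctions
obtenues par int\'egration sur les fibres, \emph{Invent. Math.} 68 (1982),
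129--174.

\bibitem[Be]{Be} B. Berndtsson, Complex Brunn-Minkowski theory and positivity
of vector bundles, arXiv:1807.05844.

\bibitem[BPW]{BPW} B. Berndtsson, M. P\u{a}un and X. Wang, Algebraic fiber
spaces and curvature of higher direct images, \emph{J. Inst. Math. Jussieu} 21
(2022); arXiv:1704.02279.

\bibitem[CDGP]{CDGP} P. Candelas, X. de la Ossa, P. Green and L. Parkes, A
pair of Calabi-Yau manifolds as an exactly soluble superconformal theory,
\emph{Nuclear Phys. B} 359 (1991), 21--74.

\bibitem[DK]{DK} J.-P. Demailly and J. Koll\'ar, Semi-continuity of complex
singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds,
\emph{Ann. Sci. \'Ecole Norm. Sup.} 34 (2001), 525--556.

\bibitem[DGG]{DGG} E. Di Nezza, V. Guedj and H. Guenancia, Families of
singular K\"ahler-Einstein metrics, \emph{J. Eur. Math. Soc.} 25 (2023),
2697--2762.

\bibitem[GST]{GST} O. Garc\'{\i}a-Prada, D. Salamon and S. Trautwein, Complex
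structures, moment maps, and the Ricci form, arXiv:1805.00536.

\bibitem[Hu]{Hu} Z. Huang, Asymptotic flatness of the Weil-Petersson metric on
Teichm\"uller space, \emph{Geom. Dedicata} 110 (2005), 81--102.

\bibitem[Ko]{Ko} N. Koiso, Einstein metrics and complex structures,
\emph{Invent. Math.} 73 (1983), 71--106.

\bibitem[Lo]{Lo} S. {\L}ojasiewicz, \emph{Ensembles semi-analytiques}, IHES
notes, 1965.

\bibitem[Ru]{Ru} W.-D. Ruan, Degeneration of K\"ahler-Einstein manifolds I:
the normal crossing case, arXiv:math/0303112.

\bibitem[Sch]{Sch} G. Schumacher, Positivity of relative canonical bundles and
applications, \emph{Invent. Math.} 190 (2012), 1--56; arXiv:1201.2930.

\bibitem[Siu]{Siu} Y.-T. Siu, Curvature of the Weil-Petersson metric in the
moduli space of compact K\"ahler-Einstein manifolds of negative first Chern
class, in \emph{Contributions to Several Complex Variables}, Vieweg, 1986,
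261--298.

\bibitem[Ti]{Ti} G. Tian, Smoothness of the universal deformation space of
compact Calabi-Yau manifolds and its Petersson-Weil metric, in
\emph{Mathematical Aspects of String Theory}, World Scientific, 1987, 629--646.

\bibitem[TY]{TY} W.-K. To and S.-K. Yeung, Finsler metrics and Kobayashi
hyperbolicity of the moduli spaces of canonically polarized manifolds,
\emph{Ann. of Math.} 181 (2015), 547--586.

\bibitem[Tr]{Tr} A. Tromba, On a natural algebraic affine connection on the
space of almost complex structures and the curvature of Teichm\"uller space
with respect to its Weil-Petersson metric, \emph{Manuscripta Math.} 56 (1986),
475--497.

\bibitem[VZ]{VZ} E. Viehweg and K. Zuo, On the Brody hyperbolicity of moduli
spaces for canonically polarized manifolds, \emph{Duke Math. J.} 118 (2003),
103--150.

\bibitem[Wo]{Wo} S. Wolpert, Chern forms and the Riemann tensor for the moduli
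space of curves, \emph{Invent. Math.} 85 (1986), 119--145.

\end{thebibliography}

\end{document}
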